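\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newenvironment{rem}{\medskip\noindent{\it Remark:\/} }{\medskip}

\title{K\"ahler and complex structures on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every symplectic form with finitely generated group of periods on an open
manifold is the K\"ahler form of an integrable complex structure. In
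particular, every closed symplectic manifold becomes K\"ahler when one point
is removed. The main step is to prove that an almost complex structure on an
open manifold of any dimension is homotopic to an integrable one. The proof
uses toric foliations, finite groups of unitary matrices and the
Becker--Gottlieb transfer.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A symplectic form $\om$ on a manifold $X$ is \emph{K\"ahler} if there is an
integrable complex structure $I$ on $X$ such that
$$g(v,w)=\om(v,Iw)$$
is a Riemannian metric. Almost complex structures with this property always
exist. On a closed manifold, Hodge theory puts strong restrictions on the
existence of an integrable one, and many closed symplectic manifolds which are
not K\"ahler have been found since Thurston's example \cite{T}.

In this paper we consider \emph{open} manifolds, that is, manifolds without
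boundary having no compact component. The \emph{group of periods} of $\om$ is
the subgroup $\{\int_c\om: c\in H_2(X;\Z)\}$ of $\R$. It is finitely generated
if $\om$ is exact or integral, and also whenever $X$ has finite topological
type.

\begin{theo}\label{kahler}
Let $(X,\om)$ be an open symplectic manifold whose group of periods is
finitely generated. Then $\om$ is K\"ahler.
\end{theo}

The form $\om$ is not deformed, and nothing is assumed about its behavior at
infinity. Hence:

\begin{cor}\label{point}
Let $(M,\om)$ be a closed connected symplectic manifold and let $p\in M$. Then
the restriction of $\om$ to $M\setminus\{p\}$ is K\"ahler.
\end{cor}

The conclusion of Theorem \ref{kahler} was known for Weinstein manifolds, by
the work of Eliashberg \cite{E} and Cieliebak--Eliashberg \cite{CE}. These
have the homotopy type of a complex of half their dimension. By Gromov's
immersion theorem (Theorem \ref{gromov} below), it was also known when the
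tangent bundle of $X$ and the class $[\om]$ are pulled back from a K\"ahler
manifold of the same dimension. In general, the difficulty is to find any
complex structure on $X$. Our second theorem provides one.

\begin{theo}\label{complex}
Let $(X,J)$ be an open almost complex manifold, and let $L_1,\dots,L_r$
$(r\ge0)$ be complex line bundles on $X$. Then $J$ is homotopic to an
integrable complex structure for which every $L_i$ admits a holomorphic
structure.
\end{theo}

The case $r=0$ answers a question which goes back to the work of Gromov and
Haefliger around 1970. Gromov \cite{G1} gave a positive answer in real
dimension $4$, and Adachi \cite{A} in real dimension $6$. In real dimension
$2n$, Landweber \cite{L} and Adachi treated manifolds having the homotopy type
of a complex of dimension about $n$. To our knowledge the question has
remained open in every real dimension $2n\ge 8$. For closed manifolds the
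statement is false \cite{V}.

Both theorems come from a statement in homotopy theory. Let $\Gamma$ be the
groupoid of germs of pairs $(g,u)$, where $g$ is a local biholomorphism of
$\C^n$ and $u$ is a local holomorphic map from $\C^n$ to $(\C^*)^r$. Put
$G=U(n)\times (S^1)^r$. The derivative of $g$ and the value of $u$ define a
map of classifying spaces $B\Gamma\to BG$.

\begin{theo}\label{lift}
Let $n\ge2$ and $r\ge 0$. Every map from a CW complex of dimension at most
$2n-1$ to $BG$ lifts, up to homotopy, to $B\Gamma$.
\end{theo}

The earlier results rest on the vanishing of the homotopy groups of the fiber
of $B\Gamma\to BG$ up to degree about $n$. We do not determine any further
homotopy group. Instead we observe that the known vanishing places the whole
lifting problem in the stable range, so that there is a single obstruction $e$
in a twisted cohomology group of $BG$. The class $e$ has a canonical
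trivialization over each finite subgroup of $G$. We construct toric foliations
which extend these trivializations, and deduce by a transfer argument that
certain relative versions of $e$ have \emph{bounded} order. Finite subgroups
approximate the normalizer of the maximal torus in homology with finite
coefficients, and this forces $e=0$.

Several questions are left open. We do not know whether the hypothesis on the
periods in Theorem \ref{kahler} is needed. Our K\"ahler metrics are not
asserted to be complete. Finally, Theorem \ref{complex} concerns existence
only. A classification of complex structures on open manifolds up to
concordance would require the homotopy groups that our argument avoids.

\section{Notation and background}

Haefliger \cite{H1,H2} reduced the existence of foliations and of integrable
geometric structures on open manifolds to lifting problems for classifying
spaces of groupoids. Landweber \cite{L} applied this to complex structures,
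and proved that for $r=0$ the fiber of $B\Gamma\to BG$ is $(n-1)$-connected.
In the other direction, Bott's vanishing theorem \cite{B} shows that there is
no lift over the $(2n+2)$-skeleton of $BG$.

The ingredients that we add to this theory have their own history. Bott and
Heitsch \cite{BH} used finite linear groups to study the integral cohomology
of Haefliger spaces; see Nariman \cite{N} for more recent work on flat bundles
and these spaces. The combination of the transfer with finite subgroups of the
normalizer of a maximal torus is used by Milnor \cite{M}. The foliations of
\S\ref{s-toric} are non-separated versions of the quotients which define toric
varieties and stacks \cite{C,BCS}; related foliations appear in \cite{MV}. The
stable obstruction to sections of a fibration is classical; see \cite{KW}.

Manifolds are smooth, Hausdorff and second countable. A map is
\emph{$k$-connected} if its homotopy fibers are $(k-1)$-connected. In
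homotopy-theoretic arguments, spaces are tacitly replaced by their singular
complexes. Theorems \ref{kahler} and \ref{complex} are classical for surfaces,
so we assume throughout that $n\ge2$.

\subsection{Holomorphic Haefliger structures}

The objects of $\Gamma$ are the points of $\C^n$. An arrow from $x$ to $g(x)$
is the germ at $x$ of a pair $(g,u)$ as above, and
$$(g',u')\,(g,u)=\big(g'\circ g,\ (u'\circ g)\,u\big).$$
The set of arrows carries the sheaf topology. A \emph{$\Gamma$-structure}
$\xi$ on a space $Y$ is given by an open cover $\{U_i\}$, continuous maps
$f_i:U_i\to\C^n$, and a continuous cocycle
$\gamma_{ij}:U_i\cap U_j\to\Gamma$, where $\gamma_{ij}(y)$ is an arrow from
$f_j(y)$ to $f_i(y)$. Applying $(g,u)\mapsto(dg_x,u(x))$ to the cocycle gives
a complex vector bundle $\nu(\xi)$ of rank $n$, together with $r$ complex line
bundles. We call these the \emph{normal data} of $\xi$. Two structures are
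\emph{concordant} if they are the ends of a structure on $Y\times[0,1]$. The
space $B\Gamma$ classifies $\Gamma$-structures up to concordance \cite{H2}.

We regard $B\Gamma\to BG$ as a fibration, and denote its fiber by $F$. A map
$Y\to BG$ amounts to bundles $(E;L_1,\dots,L_r)$ on $Y$. Up to homotopy, a
\emph{lift} of this map is a $\Gamma$-structure on $Y$ together with an
isomorphism of its normal data with $(E;L_1,\dots,L_r)$.

A complex atlas on a $2n$-manifold $X$, together with $r$ holomorphic line
bundles, defines a $\Gamma$-structure with a tautological isomorphism
$TX\cong\nu$. We call such a structure \emph{regular}.

\begin{theo}[Haefliger \cite{H1,H2}; see also \cite{L}]\label{haef}
Let $X$ be an open $2n$-manifold, let $\xi$ be a $\Gamma$-structure on $X$,
and let $\phi:TX\to\nu(\xi)$ be an isomorphism of real vector bundles. Then
the pair $(\xi,\phi)$ is concordant to a regular structure with its
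tautological isomorphism.
\end{theo}

This is usually stated for $r=0$, but the germs $u$ play no role in the proof.
Gluing neighborhoods of the graphs of the $f_i$ in $U_i\times\C^n$ gives a
manifold with a $\Gamma$-structure defined by submersions to $\C^n$, and $\xi$
is the pull-back of this structure by a section. The Gromov--Phillips theorem
deforms the section to a map transverse to the resulting foliation, with
normal derivative homotopic to $\phi$. The pull-back by this map is regular.

\subsection{Results from the $h$-principle}

An open manifold $X$ contains a polyhedron $K$ of positive codimension, called
a \emph{spine}, such that $X$ can be moved by an isotopy of embeddings into
any neighborhood of $K$ \cite[\S4.3]{EM}. Also, $X$ has the homotopy type of a
CW complex of dimension less than $\dim X$. We shall use the following two
standard facts.

\begin{enumerate}
\item[(a)] (Holonomic approximation \cite[Theorem 3.1.1]{EM}.) Let $s$ be a
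section of the jet bundle $J^2(X,\R)$, and let $\mathcal R$ be an open set
containing its image. Then there are a diffeomorphism $h$ of $X$ isotopic to
the identity, and a function defined near $h(K)$ whose $2$-jet takes values in
$\mathcal R$.

\item[(b)] (Gromov's theorem on open invariant relations
\cite[\S7.2]{EM}.) Let $Q$ be an open manifold and $W$ a complex manifold.
Every fiberwise injective bundle map $TQ\to TW$ with totally real images is
homotopic, through such maps, to the differential of an immersion.
\end{enumerate}

We also need the equidimensional case of Gromov's theorem on symplectic
immersions.

\begin{theo}[Gromov {\cite[\S3.4.2]{G2}, \cite{G3}}]\label{gromov}
Let $(X,\om)$ and $(W,\sigma)$ be symplectic manifolds of the same dimension,
with $X$ open. Let $f_0:X\to W$ be a continuous map with
$f_0^*[\sigma]=[\om]$ which is covered by a fiberwise symplectic isomorphism
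$TX\to TW$. Then there is an immersion $f:X\to W$ with $f^*\sigma=\om$.
\end{theo}

\subsection{Twisted cohomology and the transfer}\label{s-transfer}

Let $\ecal$ be a parametrized spectrum over $BG$ (see \cite{MS}). For a space
$Y$ over $BG$, let $h^k(Y)$ be the group $\pi_{-k}$ of the spectrum of sections
of $\ecal$ over $Y$. By a \emph{pair} $(Y,Y_0)$ we mean any map $Y_0\to Y$ of
spaces over $BG$. The relative groups $h^k(Y,Y_0)$ are defined by the homotopy
fiber of the restriction of sections, and they fit into the usual exact
sequences.

Since $BG$ is simply connected, the homotopy groups $\pi_j$ of the fibers of
$\ecal$ form constant coefficient systems. Our spectrum will satisfy
\begin{equation}\label{range}
\pi_j=0\quad\mbox{unless}\quad n\le j\le 2n-2,
\end{equation}
and we assume this from now on. The Postnikov tower of $\ecal$ then gives a
finite filtration of $h^k(Y,Y_0)$ whose quotients are subquotients of the
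groups $H^{k+j}(Y,Y_0;\pi_j)$.

\begin{lem}\label{conn}
Let $Y_0\to Y'\to Y$ be maps over $BG$, with $Y'\to Y$ $2n$-connected. Then
$h^1(Y,Y_0)\to h^1(Y',Y_0)$ is injective.
\end{lem}

\begin{proof}
The kernel is the image of $h^1(Y,Y')$. This group is zero, because
$H^{j+1}(Y,Y';\pi_j)=0$ for $j\le 2n-2$.
\end{proof}

Let $\pi:\wt Y\to Y$ be a fiber bundle whose structure group is a compact Lie
group acting smoothly on the fiber, a closed manifold $C$. Becker and Gottlieb
\cite{BG} construct an equivariant stable map $\Sph\to\Sigma^\infty C_+$ whose
composite with the projection $\Sigma^\infty C_+\to\Sph$ has degree $\chi(C)$.
Here $\Sph$ is the sphere spectrum. Applied fiberwise, this map induces
transfers
$$\tau:h^k(\wt Y,\wt Y_0)\to h^k(Y,Y_0),$$
where $\wt Y_0$ is the pull-back of $\wt Y$ to $Y_0$. They commute with
pull-backs and with the coboundary maps of pairs. If $C$ is connected, then
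$\pi_0(\Sigma^\infty C_+)=\Z$ is generated by the inclusion of a point.
Therefore, for a trivialized bundle with connected fiber,
\begin{equation}\label{product}
\tau=\chi(C)\,i^*,\qquad\mbox{where }\ i:Y\to Y\times C,\quad i(y)=(y,c_0).
\end{equation}

\begin{lem}\label{transfer}
If $x\in h^k(Y,Y_0)$ and $\tau\pi^*x=0$, then $\chi(C)^{n-1}x=0$.
\end{lem}

\begin{proof}
The operator $\theta=\tau\pi^*-\chi(C)$ is induced by a self-map of $\ecal$
over $Y$ which is zero on the homotopy groups of the fibers. It therefore
shifts the Postnikov filtration by at least one step. By (\ref{range}) there
are $n-1$ steps, so $\theta^{n-1}=0$. Since $\theta x=-\chi(C)x$, the lemma
follows.
\end{proof}

\section{Open manifolds: Proof of Theorems \ref{kahler} and \ref{complex}}

In this section we assume Theorem \ref{lift}.

\subsection{Complex structures}

Let $(X,J)$ and $L_1,\dots,L_r$ be as in Theorem \ref{complex}, with
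$\dim X=2n$. Since $X$ has the homotopy type of a complex of dimension at most
$2n-1$, Theorem \ref{lift} gives a $\Gamma$-structure $\xi$ on $X$ with normal
data $((TX,J);L_1,\dots,L_r)$. We apply Theorem \ref{haef} to $\xi$ and the
given isomorphism $TX\cong\nu(\xi)$. The resulting regular structure consists
of a complex structure $I$ and holomorphic line bundles topologically
isomorphic to the $L_i$. At each time of the concordance, the complex
structure of the normal bundle is carried over to $TX$. This gives a homotopy
from $J$ to $I$, and proves Theorem \ref{complex}.\qed

\subsection{K\"ahler structures}

\begin{lem}\label{positive}
Let $(X,I)$ be an open complex manifold and let $\eta$ be a closed real
$(1,1)$-form on $X$. Then $I$ is homotopic to a complex structure $I'$ which
has a K\"ahler form $\sigma$ with $[\sigma]=[\eta]$.
\end{lem}

\begin{proof}
The condition $\eta+i\partial\bar\partial\phi>0$ defines an open subset
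$\mathcal R$ of $J^2(X,\R)$. Its fibers are nonempty and convex, so it has a
section. By (a), there is a function $\phi$ on a neighborhood $U$ of an
isotopic copy of a spine such that $\sigma_0=\eta+i\partial\bar\partial\phi$
is a K\"ahler form on $U$. Let $\psi:X\to U$ be an embedding isotopic in $X$
to the identity, and put $I'=\psi^*I$ and $\sigma=\psi^*\sigma_0$.
\end{proof}

We now prove Theorem \ref{kahler}. Let $t_1,\dots,t_r$ be a $\Z$-basis of the
group of periods. The period homomorphism has the form $\sum t_ia_i$, with
$a_i:H_2(X;\Z)\to\Z$. By the universal coefficient theorem, $a_i$ is
evaluation of $c_1(L_i)$ for some line bundle $L_i$. Thus
$$[\om]=\sum_i t_i\,c_1(L_i)\quad\mbox{in }H^2(X;\R).$$
Let $J$ be an almost complex structure compatible with $\om$. By Theorem
\ref{complex}, it is homotopic to a complex structure $I$ for which the $L_i$
are holomorphic. The corresponding combination of Chern forms is a closed real
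$(1,1)$-form in the class $[\om]$. Lemma \ref{positive} then gives a K\"ahler
structure $(I',\sigma)$ on $X$, with $I'$ homotopic to $J$ and
$[\sigma]=[\om]$.

The complex bundles $(TX,J)$ and $(TX,I')$ are isomorphic, and hence so are
the symplectic bundles $(TX,\om)$ and $(TX,\sigma)$. Theorem \ref{gromov},
with $f_0$ the identity, gives a local diffeomorphism $f:X\to X$ such that
$f^*\sigma=\om$. The complex structure $f^*I'$ is integrable and compatible
with $\om$.\qed

\section{The lifting problem: Proof of Theorem \ref{lift}}

\subsection{Connectivity of the fiber}

For $r=0$ the following lemma is Landweber's theorem \cite{L}. We give a proof
in order to include the line bundles.

\begin{lem}\label{fiber}
The space $F$ is $(n-1)$-connected.
\end{lem}

\begin{proof}
A map to $F$ is a $\Gamma$-structure with trivialized normal data. The
standard complex structure and the trivial line bundles on $\C^n$ define a map
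$\alpha_0:\C^n\to F$. It suffices to show that for $0\le k\le n-1$, every map
$S^k\to F$ is freely homotopic to one which factors through $\alpha_0$.

We regard $S^k$ as a round sphere in $\R^n\subset\C^n$. Let $W$ be its
$\varepsilon$-neighborhood in $\C^n$, and put $Q=W\cap\R^n$. Extend the given
map to $\alpha:W\to F$. The manifold $W$ is open and parallelizable. By
Theorem \ref{haef}, we may therefore assume that $\alpha$ is given by a
complex structure $I$ on $W$, holomorphic line bundles $L_i$, a continuous
complex trivialization $\phi:(TW,I)\to\C^n$, and continuous nowhere vanishing
sections $s_i$ of the $L_i$.

The restriction of $\phi^{-1}$ to $\R^n$ is a bundle map $TQ\to TW$ over the
inclusion, with totally real images. By (b), it is homotopic through such maps
to the differential of a totally real immersion $f:Q\to(W,I)$. After a
$C^1$-small perturbation, $f$ is real analytic near $S^k$. It then extends to
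a local biholomorphism $f:U\to(W,I)$, where $U\subset\C^n$ is a thin tubular
neighborhood of $S^k$ with the standard complex structure. Since $S^k$ is
totally real, we may take $U$ to be Stein.

The map $\alpha\circ f$ is given by the standard complex structure of $U$, the
bundles $f^*L_i$, and the trivializations $\phi\circ df$ and $f^*s_i$. By
construction, $\phi\circ df:U\to GL_n(\C)$ is homotopic to the constant map
$1$. By the Oka principle, each $f^*s_i$ is homotopic, through nowhere
vanishing sections, to a holomorphic one. Hence
$\alpha\circ f\simeq\alpha_0|_U$. Since $f|_{S^k}$ is homotopic in $W$ to the
inclusion, we conclude that $\alpha|_{S^k}\simeq\alpha_0|_{S^k}$.
\end{proof}

\subsection{The obstruction class}

For $b\in BG$, let $F_b$ be the fiber of $B\Gamma$ over $b$. Let $\fcal_b$ be
the homotopy fiber of $\Sigma^\infty (F_b)_+\to\Sph$, and let $\ecal_b$ be the
Postnikov truncation of $\fcal_b$ to degrees at most $2n-2$. The $\ecal_b$
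form a parametrized spectrum $\ecal$ over $BG$. A choice of base point
identifies $\fcal_b$ with $\Sigma^\infty F_b$, so (\ref{range}) holds by Lemma
\ref{fiber}. From now on $h^*$ denotes cohomology with coefficients in this
$\ecal$. The connecting maps
\begin{equation}\label{euler}
\Sph\longrightarrow\Sigma\fcal_b\longrightarrow\Sigma\ecal_b
\end{equation}
define a class $e\in h^1(BG)$.

Let $P\to BG$ be the fibration whose fiber $P_b$ is the space of
null-homotopies of (\ref{euler}). A point of $F_b$ gives a section of
$\Sigma^\infty(F_b)_+\to\Sph$, and hence a point of $P_b$. In this way we
obtain a map $B\Gamma\to P$ over $BG$.

\begin{lem}\label{stable}
If $e=0$, then Theorem \ref{lift} holds.
\end{lem}

\begin{proof}
After a choice of base point, the map $F_b\to P_b$ is the composite
$$F_b\longrightarrow\Omega^\infty\Sigma^\infty F_b\longrightarrow
\Omega^\infty\ecal_b .$$
The first map is $(2n-1)$-connected by Lemma \ref{fiber} and the Freudenthal
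suspension theorem. The second is $(2n-1)$-connected by the definition of
$\ecal_b$. Thus $B\Gamma\to P$ is $(2n-1)$-connected, and every map to $P$
from a complex of dimension at most $2n-1$ lifts up to homotopy to $B\Gamma$.
If $e=0$, then $P\to BG$ has a section.
\end{proof}

We need a relative version of $e$. Let $(Y,Y_0)$ be a pair over $BG$. A lift
of $Y_0$ to $B\Gamma$ gives a null-homotopy of (\ref{euler}) over $Y_0$, and
thus a class in $h^1(Y,Y_0)$ whose image in $h^1(Y)$ is the pull-back of $e$.
This class is natural for maps of pairs and depends only on the homotopy class
of the lift. It vanishes if the lift extends to $Y$.

\subsection{Finite subgroups}

We fix a universal $G$-space $EG$, and write $BK=EG/K$ for closed subgroups
$K\subset G$. Put $d=n+r$. Let $T=(S^1)^d$ be the diagonal maximal torus of
$G$, and let $N=\Sigma_n\ltimes T$ be its normalizer. For $q\ge1$ we set
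$$T_q=\{t\in T: t^q=1\},\qquad N_q=\Sigma_n\ltimes T_q .$$
An element $(g,u)$ of $G$ defines an arrow of $\Gamma$ from $0$ to $0$, with
$g$ linear and $u$ constant. Since $N_q$ is finite, the transition functions
of $EG\to BN_q$ are locally constant. They therefore form a $\Gamma$-cocycle,
with all $f_i=0$. We call the resulting lift of $BN_q\to BG$, as well as its
pull-back to $BT_q$, the \emph{flat lift}. It defines a class
$$e_q\in h^1(BN,BN_q).$$
If $q$ divides $q'$, then $e_{q'}$ restricts to $e_q$.

\subsection{Toric foliations}\label{s-toric}

We now fix $q$, and extend the flat lift of $BT_q$ to a much larger space. Put
$k=d+n$. Let $A=T\times(S^1)^n$, a torus of dimension $k$, and define
$$\rho:A\to U(k),\qquad
\rho(t,t')=\diag(t_1^q,\dots,t_d^q,\,t'_1,\dots,t'_n).$$
We let $A$ act on $U(k)$ by left multiplication through $\rho$, and on $EG$
through $T$. The action on the product is free, and we put
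$$Y_q=(EG\times U(k))/A .$$
This is a space over $BT$, and hence over $BG$. The subgroup
$T_q\times\{1\}$ of $A$ acts trivially on $U(k)$, so the point $1\in U(k)$
defines a map $BT_q\to Y_q$ over $BT$.

\begin{lem}\label{toric}
The map $BT_q\to Y_q$ factors as $BT_q\to Y_q'\to Y_q$, where $Y'_q\to Y_q$ is
$2n$-connected and the flat lift of $BT_q$ extends to $Y_q'$.
\end{lem}

\begin{proof}
\emph{Step 1: a locally free action.} Consider the representation
$$V=\C^n\oplus V',\qquad V'=(\C^k)^{\oplus(n+1)},$$
of $A$, in which $(t,t')$ acts on $\C^n$ by $\diag(t_1,\dots,t_n)$ and on each
copy of $\C^k$ by $\rho(t,t')$. Let $m=\dim V$, and let $\chi_1,\dots,\chi_m$
be the characters of the coordinates. Writing characters additively, we put
$$\Lambda=\Big\{\lambda\in\Q^m:\ \sum_j\lambda_j\chi_j=0\Big\}.$$
Any set $S$ of $n$ indices misses one of the $n+1$ copies of $\C^k$, and the
characters of that copy form a rational basis of the characters of $A$. Hence
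$\Lambda$ projects onto $\Q^S$. It follows that the minor with columns $S$ is
a nonzero polynomial on the space $\Lambda^n$ of $n\times m$ matrices with
rows in $\Lambda$. We can therefore choose an integer matrix $R\in\Lambda^n$
\emph{all of whose $n\times n$ minors are nonzero}.

For $1\le l\le r$, choose an index $c(l)$ such that
$\chi_{c(l)}(t,t')=t_{n+l}^q$. Let $D$ be the abelian complex Lie group of all
$(w,u)\in(\C^*)^m\times(\C^*)^r$ such that
$$\prod_{j=1}^m w_j^{R_{ij}}=1\quad(1\le i\le n),\qquad
u_l^q=w_{c(l)}\quad(1\le l\le r).$$
It acts diagonally on $V$ through $w$. Its Lie algebra is identified with
$\dd=\ker R\subset\C^m$, which has dimension $m-n$. The formula
$$a=(t,t')\longmapsto\big(\chi_1(a),\dots,\chi_m(a);\,
t_{n+1},\dots,t_{n+r}\big)$$
defines a homomorphism $A\to D$ compatible with the actions on $V$.

Let $Z\subset V$ be the set of points with at most $n$ vanishing coordinates.
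Its complement is a finite union of linear subspaces of real codimension
$2n+2$, so $Z$ is $2n$-connected. The infinitesimal action at $z\in Z$ is
$$\iota_z:\dd\to V,\qquad \iota_z(\zeta)=(\zeta_1z_1,\dots,\zeta_mz_m).$$
It is injective, since by the choice of $R$ a nonzero element of $\ker R$ has
more than $n$ nonzero coordinates. Thus the orbits of $D$ form a holomorphic
foliation of $Z$ of codimension $n$.

\medskip
\emph{Step 2: the associated $\Gamma$-structures.} Let $\wt Y\to Y$ be a
principal $A$-bundle with an equivariant map $z:\wt Y\to Z$. We claim that $Y$
carries a natural $\Gamma$-structure, whose normal bundle has fibers
$V/\iota_z\dd$ and whose line bundles are associated with the characters
$t_{n+1},\dots,t_{n+r}$.

Extend the structure group, and the map $z$, from $A$ to $D$. By a
\emph{slice} we mean a holomorphically embedded $n$-dimensional polydisc
$\Delta\subset Z$ transverse to the orbits. For every slice, the action map
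$D\times\Delta\to Z$ is a local biholomorphism. So we can cover $Y$ by open
sets $U_i$ carrying sections of the $D$-bundle whose composites $f_i$ with $z$
take values in slices $\Delta_i$. On overlaps we have $f_i=\delta_{ij}f_j$,
where $\delta_{ij}$ is a continuous cocycle with values in $D$. For
$y\in U_i\cap U_j$, the implicit function theorem gives a unique germ of
holomorphic map
$$\delta=(w,u):(\Delta_j,f_j(y))\longrightarrow (D,\delta_{ij}(y))$$
such that $\delta(x)x\in\Delta_i$ for all $x$. We set
$$\gamma_{ij}(y)=\big(x\mapsto\delta(x)x,\ u\big).$$
By uniqueness, $\gamma_{ij}$ is continuous for the sheaf topology and is a
cocycle. The tangent space of a slice at $x$ is $V/\iota_x\dd$, and on these
spaces the derivative of $x\mapsto\delta(x)x$ at $f_j(y)$ is induced by
$\delta_{ij}(y)$. This proves the claim.

\medskip
\emph{Step 3: the space $Y'_q$.} Let $z_0\in Z$ be the point whose first $n$
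coordinates are $0$ and whose other coordinates are $1$. Then $\iota_{z_0}$ is
an isomorphism of $\dd$ onto $V'$. For $g\in U(k)$ we put
$$\kappa_g=g^{\oplus(n+1)}\circ\iota_{z_0}:\ \dd\longrightarrow V'\subset V .$$
Both $\iota_z$ and $\kappa_g$ belong to the space $\Inj$ of injective linear
maps $\dd\to V$. This space is homotopy equivalent to $U(m)/U(n)$, and is thus
$2n$-connected. The torus $A$ acts on it through $V$, and
$$\iota_{az}=a\,\iota_z,\qquad \kappa_{\rho(a)g}=a\,\kappa_g\qquad(a\in A).$$
Hence $A$ acts on the space
$$\Omega=\{(g,z,\beta):\ g\in U(k),\ z\in Z,\ \beta\mbox{ a path in }\Inj
\mbox{ from }\iota_z\mbox{ to }\kappa_g\}.$$
We define $Y_q'=(EG\times\Omega)/A$. The projection $\Omega\to U(k)$ is an
equivariant fibration, whose fibers are homotopy fibers of the map
$Z\to\Inj$ between $2n$-connected spaces. These fibers are
$(2n-1)$-connected, and so $Y'_q\to Y_q$ is $2n$-connected.

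By Step 2, the coordinate $z$ defines a $\Gamma$-structure on $Y_q'$, and its
line bundles are those pulled back from $BG$. The cokernels of the maps
$\beta(s)$ form a vector bundle on $Y_q'\times[0,1]$. At $s=0$ it is the
normal bundle. At $s=1$ it is associated with the representation $V/V'=\C^n$,
so it is the rank $n$ bundle pulled back from $BG$. This identifies the two
bundles, canonically up to homotopy, and gives a lift of $Y_q'\to BG$.

\medskip
\emph{Step 4: restriction to $BT_q$.} The group $T_q$ acts trivially on $V'$.
It therefore fixes the point $(1,z_0,\beta_0)\in\Omega$, where $\beta_0$ is
the constant path at $\iota_{z_0}=\kappa_1$. This point defines the required
map $BT_q\to Y_q'$. To compute the pulled-back $\Gamma$-structure, we may use
a single slice, namely a small polydisc about $z_0$ in
$z_0+(\C^n\oplus0)$. The group $T_q$ preserves this slice and acts on it by
$\diag(t_1,\dots,t_n)$. So the germs $\delta$ of Step 2 are constant, and the
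cocycle is the one which defines the flat lift. Since $\beta_0$ is constant,
the identification of the normal data is also that of the flat lift.
\end{proof}

\subsection{A uniform bound on the order of $e_q$}

\begin{lem}\label{order}
Let $M=(n!)^{2n-2}$. Then $Me_q=0$ for every $q\ge1$.
\end{lem}

\begin{proof}
Embed $U(n)$ in $U(k)$ as the lower right block. It contains
$\rho(\{1\}\times(S^1)^n)$ and commutes with $\rho(T\times\{1\})$. We put
$$B_q=\big(EG\times (U(n)\backslash U(k))\big)/T,$$
so that we have maps
$$BT_q\longrightarrow Y_q'\longrightarrow Y_q
\stackrel{\pi}{\longrightarrow}B_q\longrightarrow BT\longrightarrow BN .$$
The map $\pi$ is a fiber bundle with structure group $U(n)$. Its fiber is the
flag manifold $C=(S^1)^n\backslash U(n)$, which is connected and has
$\chi(C)=n!$. Since $T_q$ acts trivially on $U(k)$, the pull-back of this
bundle to $BT_q$ is the trivialized bundle $BT_q\times C$. The map
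$BT_q\to Y_q$ corresponds to a constant section $i$.

Let $x\in h^1(B_q,BT_q)$ be the pull-back of $e_q$. By Lemma \ref{toric}, its
image in $h^1(Y'_q,BT_q)$ is zero. By Lemma \ref{conn}, so is its image in
$h^1(Y_q,BT_q)$. The exact sequence of the triple $(Y_q,BT_q\times C,BT_q)$
now shows that
$$\pi^*x=\partial v\quad\mbox{in }\ h^1(Y_q,BT_q\times C),$$
where $\partial$ is the coboundary map, $v\in h^0(BT_q\times C)$ and
$i^*v=0$. By (\ref{product}),
$$\tau\pi^*x=\partial\,\tau v=n!\;\partial\, i^*v=0 .$$
Hence $(n!)^{n-1}x=0$ by Lemma \ref{transfer}.

The fiber $U(n)\backslash U(k)$ of $B_q\to BT$ is $2n$-connected. So, by Lemma
\ref{conn} again, the pull-back of $(n!)^{n-1}e_q$ to $h^1(BT,BT_q)$ is zero.
Finally, $BT\to BN$ is a covering of degree $n!$ whose pull-back to $BN_q$ is
$BT_q$. Applying Lemma \ref{transfer} to this covering, we obtain
$(n!)^{2n-2}e_q=0$.
\end{proof}

\subsection{Vanishing of the obstruction}

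We order the positive integers by divisibility. An inverse system of abelian
groups $\{C_q\}$ is \emph{pro-zero} if every $q$ has a multiple $q'$ for which
$C_{q'}\to C_q$ is zero. If $C'_q\to C_q\to C''_q$ is an exact sequence of
systems whose outer terms are pro-zero, then the middle term is pro-zero.

Let $\ecal/M$ be the cofiber of multiplication by $M$ on $\ecal$, and let
$h_M^*$ denote cohomology with coefficients in $\ecal/M$.

\begin{lem}\label{prozero}
The system $\{h_M^0(BN,BN_q)\}$ is pro-zero.
\end{lem}

\begin{proof}
Let $p$ be a prime. The inclusion of the roots of unity in $S^1$ induces an
isomorphism
$$\varinjlim_q H_*(B(\Z/q);\F_p)\cong H_*(BS^1;\F_p).$$
By the K\"unneth formula, the same holds for $T_q\subset T$. By the Serre
spectral sequence over $B\Sigma_n$, it holds for $N_q\subset N$. Thus
$$\varinjlim_q H_j(BN,BN_q;\F_p)=0\quad\mbox{for every }j.$$
Each of these groups is finite, so it maps to zero at some later stage. It
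follows by duality that $\{H^j(BN,BN_q;\Pi)\}$ is pro-zero for every
$\F_p$-vector space $\Pi$.

An abelian group $\Pi$ of finite exponent has a finite filtration whose
quotients are such vector spaces, for various $p$. So the same conclusion
holds for it. The fibers of $\ecal/M$ have only finitely many nonzero homotopy
groups, and each is annihilated by $M^2$. The lemma follows by induction on
the Postnikov tower of $\ecal/M$.
\end{proof}

We can now finish the proof of Theorem \ref{lift}. By Lemma \ref{prozero},
there is a $q$ for which the restriction
$$h_M^0(BN,BN_q)\longrightarrow h_M^0(BN,BN_1)$$
is zero. By Lemma \ref{order} and the exact sequence
$$h_M^0(BN,BN_q)\longrightarrow h^1(BN,BN_q)
\stackrel{M}{\longrightarrow}h^1(BN,BN_q),$$
the class $e_q$ comes from $h_M^0(BN,BN_q)$. Its restriction $e_1$ is therefore
zero, and so the pull-back of $e$ to $BN$ vanishes.

The fiber of $BN\to BG$ is $G/N$, whose Euler characteristic is $1$. Lemma
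\ref{transfer} gives $e=0$, and Lemma \ref{stable} completes the proof.\qed

\begin{rem}
It is essential that $M$ does not depend on $q$. The flat lifts alone show
that the pull-back of $e$ to $BN$ vanishes modulo every integer, and the toric
foliations alone show that it has finite order. These two facts would not
suffice, since the homotopy groups of $F$ might contain divisible torsion.
Step 4 of Lemma \ref{toric} is what links the two constructions.
\end{rem}

\begin{thebibliography}{BCS}

\bibitem[A]{A} M. Adachi, Construction of complex structures on open
manifolds, {\it Proc. Japan Acad. Ser. A} 55 (1979), 222--224.

\bibitem[BG]{BG} J. C. Becker and D. H. Gottlieb, The transfer map and fiber
bundles, {\it Topology} 14 (1975), 1--12.

\bibitem[BCS]{BCS} L. Borisov, L. Chen and G. Smith, The orbifold Chow ring of
toric Deligne--Mumford stacks, {\it J. Amer. Math. Soc.} 18 (2005), 193--215.

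\bibitem[B]{B} R. Bott, On a topological obstruction to integrability, in:
{\it Global Analysis}, Proc. Sympos. Pure Math. 16, Amer. Math. Soc., 1970,
127--131.

\bibitem[BH]{BH} R. Bott and J. Heitsch, A remark on the integral cohomology
of $B\Gamma_q$, {\it Topology} 11 (1972), 141--146.

\bibitem[CE]{CE} K. Cieliebak and Y. Eliashberg, {\it From Stein to Weinstein
and Back}, Amer. Math. Soc. Colloq. Publ. 59, 2012.

\bibitem[C]{C} D. Cox, The homogeneous coordinate ring of a toric variety,
{\it J. Algebraic Geom.} 4 (1995), 17--50.

\bibitem[E]{E} Y. Eliashberg, Topological characterization of Stein manifolds
of dimension $>2$, {\it Internat. J. Math.} 1 (1990), 29--46.

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, {\it Introduction to the
$h$-Principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[G1]{G1} M. Gromov, A topological technique for the construction of
solutions of differential equations and inequalities, in: {\it Actes du
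Congr\`es International des Math\'ematiciens (Nice, 1970)}, Tome 2, 221--225.

\bibitem[G2]{G2} M. Gromov, {\it Partial Differential Relations}, Springer,
1986.

\bibitem[G3]{G3} M. Gromov, Soft and hard symplectic geometry, in: {\it
Proceedings of the International Congress of Mathematicians (Berkeley, 1986)},
81--98.

\bibitem[H1]{H1} A. Haefliger, Feuilletages sur les vari\'et\'es ouvertes,
{\it Topology} 9 (1970), 183--194.

\bibitem[H2]{H2} A. Haefliger, Homotopy and integrability, in: {\it
Manifolds--Amsterdam 1970}, Lecture Notes in Math. 197, Springer, 1971,
133--163.

\bibitem[KW]{KW} J. R. Klein and E. B. Williams, Homotopical intersection
theory I, {\it Geom. Topol.} 11 (2007), 939--977.

\bibitem[L]{L} P. S. Landweber, Complex structures on open manifolds, {\it
Topology} 13 (1974), 69--75.

\bibitem[MS]{MS} J. P. May and J. Sigurdsson, {\it Parametrized Homotopy
Theory}, Math. Surveys Monogr. 132, Amer. Math. Soc., 2006.

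\bibitem[MV]{MV} L. Meersseman and A. Verjovsky, Holomorphic principal bundles
over projective toric varieties, {\it J. Reine Angew. Math.} 572 (2004),
57--96.

\bibitem[M]{M} J. Milnor, On the homology of Lie groups made discrete, {\it
Comment. Math. Helv.} 58 (1983), 72--85.

\bibitem[N]{N} S. Nariman, On flat manifold bundles and the connectivity of
Haefliger's classifying spaces, {\it Proc. Amer. Math. Soc.} 152 (2024).

\bibitem[T]{T} W. Thurston, Some simple examples of symplectic manifolds, {\it
Proc. Amer. Math. Soc.} 55 (1976), 467--468.

\bibitem[V]{V} A. Van de Ven, On the Chern numbers of certain complex and
almost complex manifolds, {\it Proc. Nat. Acad. Sci. U.S.A.} 55 (1966),
1624--1627.

\end{thebibliography}

\end{document}
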